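\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\wG}{\widehat{G}}

\begin{document}

\title[Envelopes of holomorphy over singular surfaces]{Envelopes of holomorphy over Stein surfaces with Seifert singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Col\c{t}oiu asked whether every open subset of a normal Stein surface has an envelope of holomorphy. In dimension three this fails, by an example of Grauert. We prove that the answer is yes when the singularities of the surface have Seifert fibred links. This covers all weighted homogeneous singularities, and in particular the cones over curves of every genus. The result follows from a version of Oka's theorem with no hypothesis at the singular points: a pseudoconvex Riemann domain over the regular part becomes Stein once its finite ends are filled in. The domain may have infinitely many sheets. The proof estimates the energy of a harmonic function along the fibres of a negative line bundle, and deduces that rotation of the fibres lifts to the deep part of every hull.
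\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An envelope of holomorphy of a complex space $D$ is a Stein space which contains $D$ as an open subset and to which every holomorphic function on $D$ extends uniquely. Open subsets of Stein manifolds have envelopes. One continues all functions as far as possible, obtains a pseudoconvex Riemann domain, and applies the theorem of Oka \cite{Ok} and Docquier--Grauert \cite{DG} that such a domain is Stein. Over a singular space this breaks down. Grauert \cite{Gr} found an open subset with no envelope in a normal Stein threefold with an isolated singularity, and Bingener \cite{Bi} gave another example. In Section 4 of \cite{Co}, Col\c{t}oiu asks whether envelopes always exist in a normal Stein space $X$ of dimension two. We answer this question for the following class of singularities.

\begin{defn}\label{defn:Seifert}
A normal surface singularity is of \emph{Seifert type} if a punctured neighborhood of it has a finite unramified covering of the form $N\setminus E$, where $N$ is a neighborhood of a smooth connected compact curve $E$ with $E^2<0$ in a smooth surface, and $E$ lies over the singular point.
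\end{defn}

Every singularity whose link is Seifert fibred is of this type (Remark \ref{rem:link}). Examples are the weighted homogeneous singularities and the singularities with smooth projectivized tangent cone. No group action on $X$ is assumed.

Our main result is Theorem \ref{thm:Oka}. Suppose that the singularities of $X$ are of Seifert type, and let $G$ be a pseudoconvex Riemann domain over $X_{\reg}$. Whenever $G$ contains a finite covering of a punctured neighborhood of a singular point, add the missing point. The theorem says that the resulting normal surface is Stein. The existence of envelopes is deduced in Theorem \ref{thm:envelope}. We do not settle the question for the other normal surface singularities; see Section \ref{sec:open}.

The closest earlier results are these. Andreotti and Narasimhan \cite{AN} solved the Levi problem for open subsets of Stein spaces with isolated singularities, and Col\c{t}oiu and Diederich \cite{CD2} extended this to Riemann domains. Both assume that the domain is locally Stein over the singular points too, which is what one does not know for a domain of existence. The relation between that condition and envelopes is studied in \cite{CD1}. Col\c{t}oiu and Tib\u{a}r \cite{CT1} proved that the universal covering of a punctured surface singularity with infinite fundamental group is Stein. This handles domains which lift to that covering, while quotient singularities reduce to the smooth case. Vector fields have been used in the Levi problem since Hirschowitz \cite{Hi}; see \cite{IMS} for recent work. They cannot be used directly here, because they all vanish at an isolated singularity.

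The difficulty is to show that the hull of a compact subset of $G$ can approach a singular point only inside one of finitely many finite coverings. Near the singular point we work in the normal bundle of $E$. We place a harmonic function $h$ between the hull and the boundary of $G$. By a computation which goes back to Grauert and Riemenschneider \cite{GRi}, the current $dh\wedge d^ch$ is plurisubharmonic. Currents of this form also appear in the work of Forn{\ae}ss and Sibony \cite{FS}. A Lelong--Jensen formula, as in Skoda \cite{Sk}, bounds the total energy of $h$ along the fibres of the bundle. At a level where this energy is very small, a point of the hull can be rotated indefinitely without leaving $G$ (Proposition \ref{prop:quiet}). The continuity principle spreads this to all deep levels, and the problem is reduced to one about Hartogs domains over Riemann surfaces. To pass from average energy to the energy on particular fibres we need a form of Oka's lemma with only logarithmic loss at the singular point. It refines, in our situation, the estimates of Takeuchi \cite{Ta} and Elencwajg \cite{El}, and is proven in Appendix \ref{app:distance}.

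For our class of surfaces the theorem also answers the question of Grauert and Remmert on domains of holomorphy and the union problem, both recorded in \cite{Co}; see Corollary \ref{cor:others}. Col\c{t}oiu and Tib\u{a}r \cite{CT2} had proven the disk property for increasing unions in dimension two. More general assertions on these two problems are made in \cite{Al}, but the union problem is still treated as open in \cite{KO}, and we do not use those assertions.

\section{Riemann domains and local maximum sets}

All spaces are Hausdorff and second countable. We write psh for plurisubharmonic, and $\mL v$ for the Levi form of $v$.

\begin{defn}
A \emph{domain} over a complex manifold $M$ is a manifold $G$, not necessarily connected, with a local biholomorphism $\pi:G\to M$. It is \emph{pseudoconvex} if every point of $M$ has a neighborhood with Stein preimage. It is \emph{bounded} if it is an open subset of a larger domain, in which the part of $G$ over any compact subset of $M$ is relatively compact.
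\end{defn}

By \cite{Ok,DG}, the part of a pseudoconvex domain over a Stein open set is Stein, and a locally pseudoconvex open subset of a pseudoconvex domain is again a pseudoconvex domain. The fibres of a bounded domain are finite, of locally bounded cardinality.

\begin{defn}
Let $X$ be a normal surface and $G$ a domain over $X_{\reg}$. A \emph{finite end} of $G$ is a connected component of $\pi^{-1}(B\setminus\{p\})$ which is a finite covering of $B\setminus\{p\}$, where $B$ is a small neighborhood of a singular point $p$. We identify an end with its restrictions to smaller $B$. By \cite{GR2}, a finite end extends to a normal branched covering of $B$ by adding one point. We denote by $\wG$ the normal surface obtained by adding all these points to $G$.
\end{defn}

\begin{defn}
A locally closed subset $S$ of a complex space is a \emph{local maximum set} if, for every non-empty compact $A\subset S$ and every continuous psh function $v$ near $A$, the maximum of $v$ on $A$ is attained on the boundary of $A$ relative to $S$. A \emph{hull} of a compact set $K$ is any compact set $Z$ such that $Z\setminus K$ is a local maximum set.
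\end{defn}

A continuous psh function near a hull $Z$ of $K$ attains its maximum over $Z$ on $Z\cap K$. We will use the following theorem of S{\l}odkowski \cite{Sl1,Sl2}.

\begin{thm}\label{thm:Slod}
In a smooth surface which carries a strictly psh function, a closed subset is a local maximum set if and only if its complement is locally pseudoconvex.
\end{thm}

The gluing step in the next proof is the one used by Rosay \cite{Ro} for polynomial hulls.

\begin{lem}\label{lem:criterion}
Let $\Omega$ be a normal surface with a continuous strictly psh function. Suppose that for every compact $K\subset\Omega$ the union of all hulls of $K$ is relatively compact. Then $\Omega$ is Stein.
\end{lem}
{\bf Proof.}
For compact sets $K\subset Q$, let $Z(Q)$ be the set of $x\in Q$ such that $v(x)\le\max_Kv$ for all continuous psh functions $v$ near $Q$. We claim that $Z(Q)$ is a hull of $K$. If not, there are a compact $A\subset Z(Q)\setminus K$ and a continuous psh function $g$ near $A$ with $\max_Ag=1$ and $g<0$ on the relative boundary of $A$. Choose an open neighborhood $U$ of $A\cap\{g\ge0\}$, relatively compact in the domain of $g$, with $\overline U\cap K=\emptyset$ and $\overline U\cap Z(Q)\subset A$. The compact set $\partial U\cap Q\cap\{g\ge0\}$ misses $Z(Q)$. So there is a continuous psh function $v\ge0$ near $Q$ with $v=0$ on $K$ and $v>g$ on $\partial U\cap Q$. The function equal to $\max(v,g)$ on $U$ and to $v$ elsewhere is psh near $Q$. It vanishes on $K$ but not on $Z(Q)$, a contradiction.

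Take for $Q$ a compact set whose interior contains $K$ and all its hulls. By the claim, there is a continuous psh function $v$ near $Q$ with $v\le0$ on $K$ and $v>1$ on $\partial Q$. Then $Q\cap\{v<1\}$ is a relatively compact open set containing $K$. It has a continuous strictly psh exhaustion, so it is Stein by \cite{Na}.

If $D\supset K$ is any Stein open set, the holomorphic hull $\widehat K_D$ has a basis of Stein Runge neighborhoods. Holomorphic and psh hulls agree in these \cite{Na,FN}, so $Z(\widehat K_D)=\widehat K_D$. Thus $\widehat K_D$ is a hull of $K$.

We can therefore exhaust $\Omega$ by Stein open sets $D_n\Subset D_{n+1}$ such that the holomorphic hull of $\overline{D_n}$ in $D_j$ lies in $D_{n+1}$ for all $j>n$. By repeated use of the Oka--Weil theorem, functions in $\mO(D_{n+1})$ are uniform limits on $\overline{D_n}$ of functions in $\mO(\Omega)$. It follows that $\mO(\Omega)$ separates points and that the holomorphic hull of $\overline{D_n}$ in $\Omega$ lies in $D_{n+1}$.
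\ \hfill $\Box$

Away from the singular points, hulls are controlled by classical methods.

\begin{lem}\label{lem:away}
Let $X$ be a normal Stein surface, $G$ a pseudoconvex domain over $X_{\reg}$, and $K\subset G$ compact. There are a bounded pseudoconvex domain $G'\subset G$, lying over a relatively compact subset of $X$, and a closed set $Q\subset G'$, proper over $X_{\reg}$, such that every hull $Z$ of $K$ in $\wG$ satisfies $Z\subset\widehat{G'}$ and $Z\cap G\subset Q$.
\end{lem}
{\bf Proof.}
Let $q$ be a smooth strictly psh exhaustion of $X$. All hulls of $K$ lie over a fixed sublevel set of $q$, so we may assume that $G$ does. Over a larger sublevel set, take a resolution $\widetilde X$ which is the blow-up of an ideal $(f_1,\dots,f_m)$ vanishing exactly at the singular points. Put $\varrho=\log\sum|f_i|^2+q$. Then $dd^c\varrho$ extends to a K\"ahler form $\widetilde\omega$ on $\widetilde X$, and $|d\varrho|\le Ce^{-\varrho/2}$. A ball minus a curve is Stein, so $G$ is pseudoconvex over $\widetilde X$.

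Cover the closure of $\pi(G)$ in $\widetilde X$ by finitely many coordinate balls. The Euclidean boundary distances $\delta_\alpha$ of $G$ over these balls give psh functions $-\log\delta_\alpha$, whose differences are bounded over slightly smaller balls. Choose smooth functions $\chi_\alpha\le0$ which vanish on still smaller balls forming a cover and are very negative near the edges. Then
\[\varphi=\max_\alpha(-\log\delta_\alpha+\chi_\alpha)+a\varrho\]
is continuous and psh on $G$ for large $a\ge1$. A psh function is bounded above near each added point of $\wG$ and extends across it \cite{GR1}. So after increasing $a$ by one, $e^\varphi$ is a continuous psh function on $\wG$ which vanishes at the added points. Let $b=\max_K\varphi$, and let $U$ be the union of the components of $\{\varphi<b+2\}$ which meet $K$. Every hull of $K$ lies in $\widehat U\cap\{\varphi\le b\}$.

The metric $g=e^{-2a\varrho}\widetilde\omega$ is complete near the exceptional curves. The $g$-balls of a fixed small radius about points of $U$ lift to $G$, and $\varphi$ varies by less than $1/2$ on them. Let $d$ be the distance to $K$, measured by $g$-lengths of paths in $U$. It follows that the sublevel sets of $d$ are relatively compact in $G$. Convolution on these balls and a partition of unity give a smooth function $\tilde d\ge1$ on $U\cap\{\varphi<b+1\}$, with $\tilde d-d$ bounded, whose first two derivatives are $O(e^{-2a\varrho})$ with respect to $\widetilde\omega$. Since
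\[\mL(e^{4a\varrho}\tilde d)\ge-e^{4a\varrho}\bigl(|\partial\tilde d|^2+|\mL\tilde d|\bigr)\ge-C\widetilde\omega,\]
the function $\psi=e^{4a\varrho}\tilde d+a'\varrho$ is psh for large $a'$. As before, we may assume that $e^\psi$ extends continuously by zero to the added points. With $b'=\max_K\psi$, take
\[G'=U\cap\{\varphi<b+\tfrac12,\ \psi<b'+1\},\qquad Q=U\cap\{\varphi\le b,\ \psi\le b'\}.\]
Over a compact subset of $X_{\reg}$ a bound on $\psi$ is a bound on $d$, so these sets have the required properties.
\ \hfill $\Box$

\begin{rem}\label{rem:link}
A Seifert fibred link has a finite covering which is either $S^3$ or a circle bundle over a surface of positive genus. By \cite{GR2} this covering is the link of a normal singularity. In the first case that singularity is smooth \cite{Mu}, and we blow it up. In the second case its minimal resolution has one smooth exceptional curve \cite{Ne}. So such singularities satisfy Definition \ref{defn:Seifert}.
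\end{rem}

\section{Domains over the complement of a negative curve}\label{sec:model}

Let $E\subset N$ be as in Definition \ref{defn:Seifert}, and let $L$ be the normal bundle of $E$. Choose a Hermitian metric on $L$ such that $\tau=-\log\|\cdot\|$ satisfies
\[dd^c\tau=-\omega_E,\]
where $\omega_E$ is the pullback of a K\"ahler form on $E$. Put $Y_r=\{r<\tau<\infty\}\subset L$. We call $\tau$ the \emph{depth}. For large $r$, a smooth tubular neighborhood identifies $Y_r$ with a punctured neighborhood of $E$ in $N$. So $Y_r$ has two complex structures, the linear structure $J_0$ and the structure $J$ of $N$.

If $(z,w)$ are local holomorphic coordinates with $E=\{z=0\}$, we call $(\log z,w)$ \emph{logarithmic coordinates}, and we write $|\xi|$ for the length of a vector in them. In these coordinates $J-J_0$ and its derivatives are $O(e^{-\tau})$. For both structures we have
\begin{equation}\label{eqn:Levi}
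\mL(1/\tau)(\xi)\ge c\,\tau^{-3}|\xi|^2
\end{equation}
at large depth. A finite end of a domain over $Y_r$ is a component of the part over some $Y_s$ which is a finite covering of $Y_s$.

\subsection{The boundary distance}
Let $\dist$ be the distance for a rotation invariant metric comparable to $|d\log z|^2+\tau^6|dw|^2$. The following statement holds for each of $J$ and $J_0$. It is proven in Appendix \ref{app:distance}.

\begin{prop}\label{prop:distance}
There are constants $A$, $r_0$, $\delta_0$ with the following property. Every domain $G$ over $Y_r$, $r\ge r_0$, carries a function $\delta_G:G\to(0,\delta_0]$, which is the radius of the largest ball of a fixed family that lifts to $G$, truncated at $\delta_0$. It is Lipschitz for $\dist$ and comparable to $\min(1,\dist(\cdot,\partial G))$, with constants independent of $G$. If $G$ is pseudoconvex, then
\[\Phi_G=e^{A/\tau}\delta_G^{-2}\]
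is psh.
\end{prop}

We take $r_0$ so large that $e^{A/\tau}\le2$. Now fix a bounded pseudoconvex domain $G$ over $Y_r$ and a constant $0<c_0\le\delta_0$. The sets $\{\delta_G\ge c\}$ are proper over $Y_r$.

\begin{defn}\label{defn:admissible}
A closed local maximum set $Z\subset G$ is \emph{admissible} if
\begin{enumerate}
\item $Z$ is proper over $Y_r$;
\item $\delta_G\ge c_0$ on $Z\cap\{\tau=r+1\}$;
\item for some $s$, the set $Z\cap\{\tau>s\}$ is contained in finitely many finite ends (it may be empty).
\end{enumerate}
\end{defn}

We want to show that $s$ and the ends in (3) can be chosen independently of $Z$. From now on the constants $C$ and $c$ may depend on $G$ and $c_0$, but never on $Z$.

\begin{lem}\label{lem:plates}
Let $M$ be a sufficiently large constant and let $Z$ be admissible. Over $Y_{r+2}$, the complement in $G$ of $\{\Phi_{G\setminus Z}<M\}$ is the disjoint union of $P_0=\{\Phi_G\ge M\}$ and a closed set $P_1$. The set $P_1$ contains all points within a fixed distance of $Z$, and $\delta_G\ge c_0/4$ on $P_1$. The distance between $P_0$ and $P_1$ is bounded below, and the complement of $P_0\cup P_1$ is locally pseudoconvex.
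\end{lem}
{\bf Proof.}
Deep in a finite end we have $\delta_G=\delta_0$. The maximum principle for $\Phi_G$ on $Z\cap\{r+1\le\tau\le s'\}$, with $s'$ large, gives $\delta_G\ge c_0/2$ on $Z\cap\{\tau\ge r+1\}$. A point where $\Phi_{G\setminus Z}\ge M>\Phi_G$ is within $CM^{-1/2}$ of $Z$. Conversely, $\Phi_{G\setminus Z}\ge M$ within $cM^{-1/2}$ of $Z$. Since $\delta_G$ is Lipschitz, this gives everything but the last assertion. That one follows from Proposition \ref{prop:distance}, because $G\setminus Z$ is pseudoconvex by Theorem \ref{thm:Slod}.
\ \hfill $\Box$

\subsection{The potential of an admissible set}
Until Theorem \ref{thm:linear} has been proven, the complex structure is $J_0$. We use the K\"ahler form
\[\omega=dd^c(-\log\tau)=\tau^{-1}\omega_E+\tau^{-2}d\tau\wedge d^c\tau.\]
Let $Z$ be admissible. Consider the functions on $G\cap\{\tau>r+2\}$ which are local $H^1$ limits of functions equal to $0$ near $P_0$ and to $1$ near $P_1$. They form a closed convex set, stable under truncation. By conditions (1) and (3), one of them has finite Dirichlet integral: we can take it to be locally constant at large depth. Let $h$ be a minimizer of the Dirichlet integral with $0\le h\le1$. It is harmonic outside $P_0\cup P_1$. Put
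\[\Theta=dh\wedge d^ch,\]
and let $\beta$ be the form equal to $dd^ch$ outside $P_0\cup P_1$ and to zero on $P_0\cup P_1$. The support of $h$ is proper over $Y_{r+2}$. Lemma \ref{lem:GR} gives, in the sense of currents,
\begin{equation}\label{eqn:GR}
d\Theta=-dh\wedge\beta,\qquad dd^c\Theta\ge|\beta|_\omega^2\,dV_\omega.
\end{equation}

\begin{lem}\label{lem:Jensen}
For $s\ge r+5$ we have
\[\int_{\tau\ge r+4}\omega_E\wedge\Theta\le C,\qquad\int_{s\le\tau\le s+1}d\tau\wedge d^c\tau\wedge\Theta\le C,\qquad\int_{\tau\ge s}dd^c\Theta\le\frac Cs.\]
\end{lem}
{\bf Proof.}
By Lemma \ref{lem:plates} there is a uniformly Lipschitz function $h_0$ equal to $0$ near $P_0$ and to $1$ near $P_1$. Compare $h$ with $h-\epsilon\chi^2(h-h_0)$, where $\chi$ is a cutoff in $\tau$. Since $G$ is bounded, the resulting Caccioppoli inequality shows that $\Theta$ has mass at most $C$ on $\{r+3\le\tau\le r+4\}$.

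Let $f\ge0$ be a smooth function of $\tau$ as follows. It vanishes for $\tau\le r+3$, is independent of $s$ on $[r+3,r+4]$, and equals $\tau$ on $[r+4,s-\frac12]$. It is concave on $[r+4,\infty)$, has $f''\le-\frac13$ on $[s,s+1]$, and is constant for $\tau\ge s+2$. We integrate by parts against $f(\tau)\chi(\tau/T)$, where $\chi$ is now $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The form $dd^c\chi(\tau/T)$ is bounded by $C\omega$, and $\int\Theta\wedge\omega<\infty$. So its contribution tends to zero as $T\to\infty$. Using $dd^cf=f''d\tau\wedge d^c\tau-f'\omega_E$, we obtain
\[\int f\,dd^c\Theta+\int_{\tau\ge r+4}\bigl(f'\omega_E-f''d\tau\wedge d^c\tau\bigr)\wedge\Theta\le C.\]
All three integrands are non-negative, and $s$ is arbitrary. The lemma follows.
\ \hfill $\Box$

\subsection{Energy along the fibres}
For $w\in E$ let $G_w$ be the part of $G$ over the fibre $L_w$. It is a flat surface with local coordinate $\log z$. We write
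\[e(w;s,H)=\int_{G_w\cap\{|\tau-s|\le H\}}\Theta\]
for the Dirichlet integral of $h$ on a band in $G_w$. It is defined for almost all $w$.

\begin{lem}\label{lem:discs}
Let $s\ge2(r+5)$ and $1\le H\le s/4$. The mean of $e(\cdot;s,H)$ over a disc in $E$ of radius $\rho<1/2$ is at most
\[C\int_{|\tau-s|\le2H}\omega_E\wedge\Theta+\frac{C|\log\rho|}{H}.\]
\end{lem}
{\bf Proof.}
Let $g(\tau)$ be a cutoff which is $1$ for $|\tau-s|\le H$ and $0$ for $|\tau-s|\ge2H$, with $|g^{(k)}|\le CH^{-k}$. The function $b(w)=\int_{G_w}g\Theta$ is the direct image of $g\Theta$ on $E$. So $dd^cb$ is the direct image of $dd^c(g\Theta)$. We claim that this measure has total variation at most $C/H$.

Lemma \ref{lem:Jensen} gives this bound for $dd^cg\wedge\Theta$ and for $g\,dd^c\Theta$. On the support of $g$ we have $|d\tau|_\omega\le Cs$. The same lemma and (\ref{eqn:GR}) show that $\Theta\wedge\omega$ and $|\beta|^2_\omega dV_\omega$ each have mass at most $C/s$ there. The remaining terms are therefore bounded by
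\[\frac CH\int|d\tau|_\omega|dh|_\omega|\beta|_\omega\,dV_\omega\le\frac CH\,s\cdot s^{-1/2}\cdot s^{-1/2}.\]
This proves the claim. The Green function of $E$ has mean $O(|\log\rho|)$ on the disc, uniformly in its pole. So the mean of $b$ on the disc exceeds its mean on $E$ by at most $C|\log\rho|/H$.
\ \hfill $\Box$

\begin{lem}\label{lem:length}
For large $s$, the mean of $\int_{G_w\cap\{|\tau-s|\le1\}}h^2$ over a disc in $E$ of radius $s^{-4}$ is at most $Cs$.
\end{lem}
{\bf Proof.}
Let $n(w,t)$ be the $L^2$ norm of $h$ on the curve $G_w\cap\{\tau=t\}$. For almost all $w$ it is absolutely continuous in $t$, and its derivative is bounded by the $L^2$ norm of $\partial h/\partial\tau$ on that curve. At a fixed depth $s_0$ we have $n(w,s_0)\le C$, because $G$ is bounded. Cover $[s_0,s+1]$ by intervals $|\tau-s_k|\le H_k$, where the $s_k$ form a geometric progression and $H_k=s_k/4$. For $|t-s|\le1$ we get
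\[n(w,t)\le C+C\sum_k\bigl(H_k\,e(w;s_k,H_k)\bigr)^{1/2}.\]
By Lemmas \ref{lem:Jensen} and \ref{lem:discs}, the quadratic mean of the right side on the disc is at most $C+C\sum_k(H_k+\log s)^{1/2}\le C\sqrt s$.
\ \hfill $\Box$

\section{Main Theorems}

\subsection{From small energy to closed orbits}
For $y\in G$ we write $e^{i\theta}y$ for the lift through $y$ of the path $\theta\mapsto e^{i\theta}\pi(y)$, $\theta\ge0$, as long as it exists. We call this lift the \emph{orbit} of $y$. An orbit which exists for all $\theta$ is periodic, since the fibres of $\pi$ are finite.

\begin{defn}
Let $\eta>0$. A number $s$ is an \emph{$\eta$-quiet level} for $Z$ if
\[\int_{|\tau-s|\le2s^{2/3}}\omega_E\wedge\Theta\le\eta\,s^{-1/3}.\]
\end{defn}

\begin{prop}\label{prop:quiet}
There are constants $\eta,c_1>0$ and $s_1$ with the following property. If $Z$ is admissible and $s\ge s_1$ is an $\eta$-quiet level, then the orbit of every $y\in Z\cap\{\tau=s\}$ exists for all $\theta$ and lies in $\{\delta_G\ge c_1/2\}$.
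\end{prop}
{\bf Proof.}
Choose $c_1$ with $\{\delta_G\le2c_1\}\subset P_0$. By a \emph{square} we mean a square of side $2\kappa$ in the coordinate $\log z$ on a fibre. We fix $\kappa$ so small that the square centered at a point with $\delta_G\ge c_1$ lifts to $G$, that it lies in $P_0$ if $\delta_G=c_1$ at its center, and that it lies in $P_1$ if its center is within $\kappa$ of $Z$.

Put $H=s^{2/3}$. By Lemmas \ref{lem:discs} and \ref{lem:length}, there is a point $w\in E$ within $s^{-4}$ of the image of $y$ such that $h$ is locally of class $H^1$ on $G_w$ and
\begin{equation}\label{eqn:fibre}
e(w;s,H)\le C\eta s^{-1/3}+Cs^{-2/3}\log s,\qquad\int_{G_w\cap\{|\tau-s|\le1\}}h^2\le Cs.
\end{equation}
Let $y'\in G_w$ be a point of depth $s$ with $\dist(y,y')\le C/s$. Rotation preserves $\dist$. So it is enough to show that the orbit of $y'$ never meets $\{\delta_G=c_1\}$.

Suppose that it first does so at time $\theta_1$. The orbit is injective on $[0,\theta_1]$. Let $m(\theta)$ be the mean of $h$ on the square centered at $e^{i\theta}y'$. Then $m(0)=1$ and $m(\theta_1)=0$. Let $l$ be the first time at which $m=1/2$. The second inequality in (\ref{eqn:fibre}) gives
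\begin{equation}\label{eqn:l}
l\le Cs.
\end{equation}
Let $a$ be the largest number in $[0,\min(l,H-1)]$ such that the map
\[(\theta,x)\mapsto e^{i\theta-x}\pi(y'),\qquad0\le\theta\le l,\quad0\le x\le a,\]
lifts through $y'$ into $\{\delta_G\ge c_1\}$. The lift extends to the rectangle enlarged by $\kappa$ on each side. If two points of that rectangle have the same image, they differ by a period of the orbit. Any period exceeds $\theta_1$, so the lift is at most two-to-one. Hence the pullback of $h$ has Dirichlet integral $I\le Ce(w;s,H)$ on the rectangle.

Consider two squares in the rectangle whose centers have $\theta$-coordinates differing by $d$. The means of $h$ on them differ by at most
\begin{equation}\label{eqn:chain}
C\Bigl(\log s+\frac d{a+\kappa}\Bigr)^{1/2}I^{1/2}.
\end{equation}
To see this, pass from each square to one of side $a+2\kappa$ by $O(\log s)$ doublings, each of which changes the mean by at most $C$ times the $L^2$ norm of the gradient on the larger square. This gives (\ref{eqn:chain}) with $(\log s)^2$ in place of $\log s$, once the two large squares are compared by integrating $\partial h/\partial\theta$. That weaker form is all we use.

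If $a<\min(l,H-1)$, then $\delta_G=c_1$ at some point $(\theta,a)$. The mean there is $0$, while $m(\theta)\ge1/2$. So $I\ge c(\log s)^{-2}$. If $a=\min(l,H-1)$, we compare $m(0)$ with $m(l)$. By (\ref{eqn:l}) we have $l/(a+\kappa)\le Cs^{1/3}$, so $I\ge cs^{-1/3}$. Both conclusions contradict (\ref{eqn:fibre}) when $\eta$ is small and $s$ is large.
\ \hfill $\Box$

\begin{prop}\label{prop:orbits}
There are constants $\tau_1$ and $c_2>0$ such that, for every admissible $Z$, the orbit of each point of $Z\cap\{\tau\ge\tau_1\}$ exists for all $\theta$ and lies in $\{\delta_G\ge c_2\}$.
\end{prop}
{\bf Proof.}
By Lemma \ref{lem:Jensen} and Fubini's theorem,
\[\int_{s_1}^\infty s^{-2/3}\Bigl(\int_{|\tau-s|\le2s^{2/3}}\omega_E\wedge\Theta\Bigr)ds\le C.\]
An interval $[R,\Lambda R]$ with $R\ge s_1$ and no quiet level contributes at least $\eta\log\Lambda$. So for a fixed large $\Lambda$, every such interval contains a quiet level. Put $\tau_1=\Lambda s_1$. A point of $Z$ of depth at least $\tau_1$ then belongs to a compact set $Z'=Z\cap\{s_-\le\tau\le s_+\}$, where $s_\pm\ge s_1$ are quiet.

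Suppose that all orbits of points of $Z'$ exist up to time $\theta$. Then $y\mapsto\Phi_G(e^{i\theta}y)$ is continuous and psh near $Z'$. By Proposition \ref{prop:quiet}, it is at most $8c_1^{-2}$ on the relative boundary of $Z'$, and therefore on $Z'$. So these orbits keep a fixed distance from the boundary of $G$, and they exist for all time.
\ \hfill $\Box$

\subsection{From closed orbits to finite ends}

\begin{thm}\label{thm:linear}
Let $G$ be a bounded pseudoconvex domain over $(Y_r,J_0)$, and fix $c_0$. There are a number $s$ and finitely many finite ends of $G$ which contain $Z\cap\{\tau>s\}$ for every admissible $Z$.
\end{thm}
{\bf Proof.}
Let $W\subset G$ be the set of points with periodic orbit. It is open, and the period is locally constant on it. Let $W_0$ be a component of $W$. Each component of $W_0\cap G_w$ is a finite covering of an annulus $\{a<\tau<b\}\subset L_w$, where $b$ may be infinite. Let $\Sigma$ be the space of these annuli. Local holomorphic sections of $W_0\to E$ give charts on $\Sigma$ in which $\Sigma\to E$ is a local biholomorphism.

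The space $\Sigma$ is Hausdorff. Indeed, suppose that two sections $\sigma,\sigma'$ over a disc $\Delta\subset E$ take values in the same annulus at points $w_n\to w$. The closed annuli bounded by the orbits of $\sigma(w_n)$ and $\sigma'(w_n)$ have their boundaries in a compact set. The part of $G$ over $\Delta$ is Stein, so the annuli themselves stay in a compact set. Their limit is a union of periodic orbits joining $\sigma(w)$ to $\sigma'(w)$. Thus $\Sigma$ is a connected Riemann surface.

Suppose that $\Sigma$ is compact. The function $b$ on $\Sigma$ is lower semicontinuous. Assume that its minimum $b_0$ is finite. Near a point where it is attained, $W_0$ contains a finite covering of $\{b_0-\epsilon<\tau<b_0\}$. This region lies on the strictly pseudoconcave side of the hypersurface $\{\tau=b_0\}$. Local sections of $\pi$ over it take values in a Stein manifold, so they extend across the hypersurface. Then the annulus extends beyond depth $b_0$, a contradiction. Therefore $b=\infty$ everywhere. The function $a$ is upper semicontinuous, hence bounded. So $W_0\cap\{\tau>s\}$ is a finite end for large $s$. Conversely, if $W_0$ contains a finite end, the annuli meeting that end form a compact open subset of $\Sigma$, and $\Sigma$ is compact.

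Let $K_1$ be the set of points of depth $\tau_1$ whose orbits exist for all time and lie in $\{\delta_G\ge c_2\}$. It is a compact subset of $W$, so it meets only finitely many components. For admissible $Z$, Proposition \ref{prop:orbits} shows that
\[Z_0=Z\cap W_0\cap\{\tau\ge\tau_1\}\]
is open and closed in $Z\cap\{\tau\ge\tau_1\}$, and that these pieces cover $Z\cap\{\tau\ge\tau_1\}$. If $Z_0$ is not empty, the maximum principle for $-\tau$ shows that it meets $K_1$. So only finitely many $W_0$ occur, and they do not depend on $Z$.

It remains to bound the depth of $Z_0$ when $\Sigma$ is not compact. In that case $W_0$ contains no finite end, so $Z_0$ is compact by Definition \ref{defn:admissible}. On the open Riemann surface $\Sigma$ choose a smooth function $f\ge0$ with $dd^cf\ge\omega_E$. Then $\tau+f$ is psh on $W_0$. Hence $\tau\le\max_{K_1\cap W_0}(\tau+f)$ on $Z_0$, and this bound does not depend on $Z$.
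\ \hfill $\Box$

\subsection{From the normal bundle to the surface}

\begin{thm}\label{thm:nonlinear}
Theorem \ref{thm:linear} also holds for the complex structure $J$.
\end{thm}
{\bf Proof.}
Let $G$ and $Z$ be pseudoconvex and admissible for $J$. Fix $M$ so large that Lemma \ref{lem:plates} applies with $M/2$, and let $P_1$ be the set it provides. Let $U$ be either $G$ or $G\setminus Z$. On $\{\Phi_U<3M\}$ the function $\Phi_U+1/\tau$ satisfies the lower bound (\ref{eqn:Levi}), and has Lipschitz constant $O(\tau^3)$ in logarithmic coordinates. This set contains the coordinate ball of radius $c\tau^{-3}$ about each point of $\{\Phi_U\le2M\}$.

We apply Richberg's smoothing \cite{Ri} to a cover by such balls with bounded overlap. On each ball we convolve at scale $\tau^{-14}$ and add a quadratic bump whose Hessian is a small multiple of $\tau^{-3}$. We then take the regularized maximum at scale $\tau^{-10}$. At large depth the result is a smooth function $\widetilde\Phi_U$ on $\{\Phi_U<2M\}$ such that
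\[|\widetilde\Phi_U-\Phi_U|<1,\qquad\mL\widetilde\Phi_U(\xi)\ge c\tau^{-3}|\xi|^2,\]
and whose first two derivatives are bounded by a fixed power of $\tau$. Since $J-J_0=O(e^{-\tau})$, this function is also psh for $J_0$ over some $Y_{r'}$. Here $r'$ does not depend on $Z$.

Over $Y_{r'}$ put
\[G^-=\{\widetilde\Phi_G<M\},\qquad Z^+=P_1\setminus\{\widetilde\Phi_{G\setminus Z}<M\}.\]
Then $G^-$ is a bounded pseudoconvex domain for $J_0$. The set $Z^+$ contains the part of $Z$ over $Y_{r'}$ and lies in the interior of $P_1$. Its complement is therefore locally pseudoconvex for $J_0$. By Theorem \ref{thm:Slod} it is a local maximum set for $J_0$. We have $\delta_G\ge c_0/4$ on $Z^+$, and $Z^+$ stays within a small distance of $Z$. So $Z^+$ is admissible in $G^-$, with a constant independent of $Z$. A finite end of $G^-$ is a finite end of $G$, and Theorem \ref{thm:linear} applied to $G^-$ finishes the proof.
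\ \hfill $\Box$

\begin{thm}\label{thm:Oka}
Let $X$ be a normal Stein surface whose singularities are of Seifert type, and let $G$ be a pseudoconvex domain over $X_{\reg}$. Then $\wG$ is Stein. In particular, $G$ is Stein if and only if it has no finite end.
\end{thm}
{\bf Proof.}
We check the hypotheses of Lemma \ref{lem:criterion}. A smooth strictly psh function on $X$ pulls back to a psh function on $\wG$ which is strictly psh on $G$. A small modification near each added point makes it strictly psh on $\wG$.

Let $K\subset\wG$ be compact. Let $B$ be the union of small closed neighborhoods of the finitely many added points in $K$. If $Z$ is a hull of $K$, then $Z\cup B$ is a hull of $(K\setminus\operatorname{int}B)\cup\partial B$. So we may assume that $K\subset G$. Take $G'$ and $Q$ from Lemma \ref{lem:away}.

Only finitely many singular points lie in the closure of $\pi(G')$. Let $p$ be one of them. Pull $G'$ back by the map $(Y_r,J)\to X_{\reg}$ given by Definition \ref{defn:Seifert}. The result is a bounded pseudoconvex domain over $Y_r$. If $Z$ is a hull of $K$, then for large fixed $r$ the preimage of $Z$ is admissible. Indeed, condition (3) holds because $Z$ is compact in $\widehat{G'}$, and conditions (1) and (2) hold, with $c_0$ independent of $Z$, because $Z\cap G\subset Q$. Finite ends of the pullback map onto finite ends of $G'$. By Theorem \ref{thm:nonlinear}, there is a neighborhood of $p$ over which all hulls of $K$ lie in the same finitely many filled ends. Over the complement of these neighborhoods they lie in a compact part of $Q$. So their union is relatively compact, and $\wG$ is Stein.

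For the last assertion, note that a Stein manifold cannot have a finite end, since all holomorphic functions extend to the added point.
\ \hfill $\Box$

\subsection{Envelopes of holomorphy}

\begin{thm}\label{thm:envelope}
Let $X$ be a normal Stein surface whose singularities are of Seifert type. Every open subset $D\subset X$ has an envelope of holomorphy. It is a normal Stein surface with a holomorphic map to $X$ which has discrete fibres and is unramified over $X_{\reg}$. The same holds for every space $D$, locally biholomorphic over $X$, whose holomorphic functions separate points.
\end{thm}
{\bf Proof.}
We may assume that $D$ is connected. Let $G$ be the domain of existence over $X_{\reg}$ of the family $\mO(D)$, constructed in the usual way from germs. Then $D_{\reg}$ is an open subset of $G$, every function in $\mO(D)$ extends to $G$, and $G$ is pseudoconvex by the Cartan--Thullen theorem. Each singular point of $D$ gives a finite end of $G$ of degree one, so $D$ is an open subset of $\wG$. By normality, holomorphic functions extend from $G$ to $\wG$. The extensions are unique because $\wG$ is irreducible. Finally, $\wG$ is Stein by Theorem \ref{thm:Oka}.
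\ \hfill $\Box$

\begin{cor}\label{cor:others}
Let $X$ be as in Theorem \ref{thm:Oka}.
\begin{enumerate}
\item If $G\to X_{\reg}$ is any covering, then $\wG$ is Stein.
\item Every domain of holomorphy $D\subset X$ is Stein.
\item Every increasing union $D$ of Stein open subsets of $X$ is Stein.
\end{enumerate}
\end{cor}
{\bf Proof.}
A covering is a pseudoconvex domain, which gives (1). In the other two cases $D_{\reg}$ is pseudoconvex over $X_{\reg}$, by the theorems of Cartan--Thullen and Behnke--Stein. If $D$ contains a punctured neighborhood of a singular point $p$, it contains $p$. In case (2) this is because functions extend to $p$. In case (3) it is because a Stein open set containing the link of $p$ contains the region inside the link. So $D$ is obtained from $D_{\reg}$ by filling in its finite ends.
\ \hfill $\Box$

\section{Remaining questions}\label{sec:open}

We have not answered Col\c{t}oiu's question for singularities whose link is not Seifert fibred, the simplest being the cusps. Lemmas \ref{lem:criterion}, \ref{lem:away} and \ref{lem:GR} make no assumption on the singularities. What is missing is an analogue of Proposition \ref{prop:orbits}. In general each Seifert piece of the link has its own rotation, and these do not agree along the tori which separate the pieces. To use the continuity principle on one piece, one would have to control the hull near those tori as well as at two quiet levels. We expect Theorem \ref{thm:Oka} to hold for all normal Stein surfaces, but we have no proof.

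\appendix

\section{Oka's lemma near a negative curve}\label{app:distance}

Here we prove Proposition \ref{prop:distance}. The argument is the same for $J$ and for $J_0$.

Choose finitely many holomorphic charts $(z,w)$, defined for $|w|<2$, in which $E=\{z=0\}$ and such that the discs $|w|<1/3$ cover $E$. Let $\gamma:\mathbb C\to[0,1]$ be smooth, with $\gamma=0$ for $|w|\le1/2$ and $\gamma=1$ for $|w|\ge3/4$. In each chart put $T=-\log|z|$, so that $T=\tau+O(1)$, and
\[\phi_1=-B\gamma(w)T^{-3},\qquad\phi_2=-3\log T-B\gamma(w).\]
At a point $y$ with $|w|\le1$, we measure a displacement $s=(s_1,s_2)$ in the coordinates $(\log z,w)$ by
\[\|s\|_y^2=|s_1|^2e^{-2\phi_1(y)}+|s_2|^2e^{-2\phi_2(y)}.\]

\begin{defn}
Fix a small $\delta_0$. For $y\in G$, let $\delta_G(y)$ be the largest $\rho\le\delta_0$ such that the ball $\{\pi(y)+s:\|s\|_y<\rho\}$ lifts to $G$ through $y$ in every chart in which $|w(y)|\le1$.
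\end{defn}

\begin{lem}\label{lem:patch}
If $B$ and the depth are large, the charts in which $|w(y)|\ge3/4$ can be omitted from this definition.
\end{lem}
{\bf Proof.}
Let $s$ be a small displacement in such a chart, and let $s'$ be the same displacement in a chart where $\gamma=0$ at $y$. Then
\[s_1'=s_1+O(|s_2|+e^{-\tau}|s_1|),\qquad s_2'=O(|s_2|+e^{-\tau}|s_1|).\]
Hence $\|s'\|^2\le(1+C\tau^{-3})|s_1|^2+C\tau^6|s_2|^2$, with $C$ independent of $B$. For large $B$ this is at most $\|s\|^2$. So each ball of the first chart lies in the ball of the same radius of the second.
\ \hfill $\Box$

\medskip
{\bf Proof of Proposition \ref{prop:distance}.}
By Lemma \ref{lem:patch}, $\delta_G$ is locally the minimum of the radii given by a fixed set of charts. So it is Lipschitz for $\dist$, and it is comparable to the truncated boundary distance.

Plurisubharmonicity is local and passes to decreasing limits. We may therefore replace $G$ by a smoothly bounded, strictly pseudoconvex, relatively compact open subset of its part over a coordinate ball. It is then enough to find, at each point $y_0$, a smooth function which has positive Levi form at $y_0$ and touches $\Phi_G$ from below there. If $\delta_G(y_0)=\delta_0$, we take $e^{A/\tau}\delta_0^{-2}$.

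Otherwise, in a chart with $|w(y_0)|<3/4$, the closed ball of radius $d=\delta_G(y_0)$ meets the boundary of $G$ at a point $x_0=y_0+s$. The Levi polynomial gives a germ $S$ of a smooth complex curve through $x_0$ which is disjoint from $G$. Since $S$ misses the open ball, its tangent line is orthogonal to $s$ for the Hermitian product $\langle\ ,\ \rangle$ of $\|\cdot\|_{y_0}$. Put $p_k=|s_k|^2e^{-2\phi_k}/d^2$, so that $p_1+p_2=1$, and define a linear form at $y_0$ by
\begin{equation}\label{eqn:ell}
\ell(\xi)=-d^{-2}\langle\xi,s\rangle-2\sum_kp_k\,\partial\phi_k(\xi).
\end{equation}
For every $\xi$, the vector with components $\xi_k+s_k(\ell+2\partial\phi_k)(\xi)$ is orthogonal to $s$. So there is a holomorphic germ $y\mapsto y+s(y)$ with values in $S$ such that $s(y_0)=s$ and $ds_k=s_k(\ell+2\partial\phi_k)$ at $y_0$.

The function $F(y)=\|s(y)\|_y^2$ satisfies $F\ge\delta_G^2$, with equality at $y_0$. At that point
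\[\partial\log F=\ell,\qquad\mL\log F=-2\sum_kp_k\,\mL\phi_k.\]
Let $\Psi=e^{A/\tau}/F$ and $\mu=A\,\partial(1/\tau)-\ell$. We have $\mL\phi_1(\xi)\ge-C\tau^{-3}|\xi|^2$. We also have $\mL\phi_2(\xi)\ge-C|\xi_2|^2$, because $-\log T$ is psh. With (\ref{eqn:Levi}) this gives
\[\Psi^{-1}\mL\Psi(\xi)\ge(cA-C)\tau^{-3}|\xi|^2-Cp_2|\xi_2|^2+|\mu(\xi)|^2.\]
On the other hand, (\ref{eqn:ell}) shows that
\[\sqrt{p_2}\,e^{-\phi_2}|\xi_2|\le d^{-1}|\langle\xi,s\rangle|+C|\xi_1|\le|\ell(\xi)|+C|\xi|.\]
So for $\tau\ge A$ we have $p_2|\xi_2|^2\le C\tau^{-6}(|\xi|^2+|\mu(\xi)|^2)$. The constants do not depend on $A$ or $G$. Choosing first $A$ and then $r_0$ large, we find that $\mL\Psi$ is positive at $y_0$.
\ \hfill $\Box$

\section{Harmonic functions on pseudoconvex sets}

For smooth boundaries, the following integration by parts goes back to \cite{GRi}. We need it with no assumption on the boundary. It is the only place, apart from Theorem \ref{thm:Slod}, where an identity special to dimension two is used.

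\begin{lem}\label{lem:GR}
Let $O$ be a locally pseudoconvex open subset of a K\"ahler surface $(M,\omega)$. Let $h\in H^1_{\mathrm{loc}}(M)$ be real and harmonic on $O$. Suppose that near each point of $M\setminus O$, after subtracting a constant, $h$ is an $H^1$ limit of functions vanishing near $M\setminus O$. Let $\beta$ be $dd^ch$ on $O$ and zero elsewhere, and put $\Theta=dh\wedge d^ch$. Then $\beta$ is locally square integrable, and on $M$ we have
\[d\Theta=-dh\wedge\beta,\qquad dd^c\Theta\ge-\beta\wedge\beta=|\beta|_\omega^2\,dV_\omega.\]
\end{lem}
{\bf Proof.}
The last equality holds because $\beta$ is a primitive real $(1,1)$-form on a surface. On $O$ we have $d\Theta=-dh\wedge dd^ch$ and $dd^c\Theta=-(dd^ch)^2$ by direct computation.

Near a point of $M\setminus O$, choose a small ball $B$ and a cutoff $\chi$ supported in $B$ and equal to $1$ on a smaller ball $B'$. We may assume that $\chi h\in H^1_0(O\cap B)$. Exhaust $O\cap B$ by smoothly bounded strictly pseudoconvex sets $O_\nu=\{\varrho_\nu<0\}$. Let $h_\nu$ be the projection of $\chi h$ to $H^1_0(O_\nu)$ for the Dirichlet product. Then $h_\nu\to\chi h$ in $H^1$. In $B'\cap O_\nu$ the function $h_\nu$ is harmonic, is smooth up to $\partial O_\nu$, and vanishes there. Define $\Theta_\nu$ and $\beta_\nu$ from $h_\nu$, extending them by zero outside $O_\nu$.

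The restriction of $\Theta_\nu$ to $\partial O_\nu$ is zero, so $d\Theta_\nu=-dh_\nu\wedge\beta_\nu$ on $B'$. For a test function $\kappa\ge0$ on $B'$, two applications of Stokes' theorem give
\[\int dd^c\kappa\wedge\Theta_\nu=-\int\kappa\,\beta_\nu\wedge\beta_\nu+\int_{\partial O_\nu}\kappa\,d^ch_\nu\wedge dd^ch_\nu.\]
Write $h_\nu=u\varrho_\nu$ near the boundary. The last integrand restricts to $\kappa u^2d^c\varrho_\nu\wedge dd^c\varrho_\nu$, which is non-negative by pseudoconvexity. Since $\Theta_\nu\to\Theta$ in $L^1(B')$, the forms $\beta_\nu$ are locally bounded in $L^2$. They converge to $\beta$ locally uniformly on $O\cap B'$ and vanish outside $O$, so they converge weakly to $\beta$. Both assertions now follow by passing to the limit.
\ \hfill $\Box$

\end{document}
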